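\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{theoi}{Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newenvironment{prv}{\par\noindent Proof:}{\hfill$\Box$\par\medskip}

\begin{document}

\title[Curves with arbitrary monodromy]{Coverings of the complete quadrilateral and curves with arbitrary monodromy in projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a curve lies on a complex projective manifold, the universal covering of the manifold induces a Galois covering of the curve. We determine the coverings obtained in this way for every smooth curve defined over a number field: they are exactly those whose group is recursively presented. This property characterizes the curves defined over number fields. The ambient manifold may be taken to be a surface, built from a covering of the plane branched along the complete quadrilateral.

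The final section draws the consequences for the group theoretical forms of the Shafarevich conjecture.
\end{abstract}

\maketitle

This article grew out of a question which underlies \cite{Nori}, \cite{BK} and \cite{Eys}. If $Z$ is a subvariety of a complex projective manifold $X$, what can the homomorphism $\pi_1(Z)\to\pi_1(X)$ be? The Shafarevich conjecture on holomorphic convexity predicted restrictions on it, and Hodge theory provides restrictions after composition with a linear representation \cite{EKPR}.

Two recent counterexamples show that such restrictions can fail for the fundamental group itself. The universal covering of the surface of \cite{OA1} is not holomorphically convex. The fourfold of \cite{OA2} contains a simple abelian surface whose fundamental group has infinite cyclic image. The latter construction goes through a curve of genus two with cyclic image, and it is the closest earlier result I know.

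These are particular homomorphisms on particular subvarieties. I will show that for a smooth curve defined over a number field every homomorphism occurs.

\begin{theoi}\label{main}
Let $C$ be a smooth connected complex projective curve which can be defined over a number field. Let $G$ be a finitely presented group and $\rho:\pi_1(C)\to G$ any homomorphism. There exist a smooth projective surface $X\supset C$ and an injection $G\hookrightarrow\pi_1(X)$ whose composition with $\rho$ is the homomorphism induced by the inclusion.

Moreover, $X$ contains a connected simple normal crossing divisor $D$ with rational components such that the image of $\pi_1(D)$ is conjugate to $G$.
\end{theoi}

Say that a Galois covering of $C$ is \emph{induced} if it is a connected component of the preimage of $C$ in the universal covering of some projective manifold containing $C$. The arithmetic hypothesis turns out to be necessary, and one gets a statement combining the theorems of Belyi and Higman.

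\begin{theoi}\label{belyi}
For a smooth connected complex projective curve $C$ the following are equivalent.
\begin{enumerate}[(i)]
\item $C$ can be defined over a number field.
\item The induced coverings of $C$ are exactly the Galois coverings with recursively presented group.
\item Every infinite cyclic covering of $C$ is induced.
\end{enumerate}
\end{theoi}

A word on the method and its sources. Killing powers of vanishing cycles in a family of curves is the idea of Bogomolov and Katzarkov \cite{BK}, put in orbifold form in \cite{Eys}. Arbitrary groups were obtained by killing the torsion of real hyperbolic groups in \cite{PP,Kap}. Branched coverings of ball quotients and a local-to-global argument are used in \cite{OA2}. Here the arrangement is always the complete quadrilateral. The relations of $G$ are encoded in a quasiconvex subgroup of the fundamental group of a non compact family of curves. Wise's malnormal special quotient theorem then allows us to transplant this subgroup into a compact orbifold.

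The first section contains this transplantation. The second one constructs the subgroup and proves Theorem \ref{main}. The last one proves Theorem \ref{belyi} and discusses subvarieties of higher dimension, which I cannot treat. Base points are mostly omitted.

\section{Orbifolds branched along the complete quadrilateral}

\subsection{Admissible orbifolds}

Let $Y=\overline{\mathcal M}_{0,5}$ be the plane blown up at the four triple points of the complete quadrilateral. Let $\partial Y$ be the union of its ten lines and $Y^\circ=Y\setminus\partial Y$. With weight $5$ on each line, $Y$ is a compact ball quotient orbifold \cite{Hir}. The mirrors in the ball are totally geodesic and meet orthogonally. Normalize the sectional curvature to be $\le-1$.

\begin{defi}
A connected complex orbifold $\cS$ over $Y$ is \emph{admissible} if $Y$ is covered by coordinate bidiscs over which $\cS$ is a disjoint union of orbifolds $[U_{a,b}/A]$. Here $U_{a,b}$ is a bidisc mapping by $(u,v)\mapsto(u^a,v^b)$ and $A\subset\mu_a\times\mu_b$. The divisor $\partial Y$ is contained in the coordinate axes, and the exponent of an axis is a multiple of $5$ if the axis lies in $\partial Y$, and is $1$ otherwise.
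\end{defi}

The degree of $\cS\to Y$ may be infinite. We pull back to $\cS$ the length metric of $Y$.

\begin{lem}\label{cat}
An admissible orbifold is developable and its universal covering is a proper $\mathrm{CAT}(-1)$ space. In this space, each connected component of the preimage of one of the ten lines is convex.
\end{lem}

\begin{prv}
The charts are coverings of open subsets of the ball, cyclically branched along each of at most two orthogonal mirrors. They are locally $\mathrm{CAT}(-1)$ by \cite[\S3]{All}. The metric is complete and locally compact since $Y$ is compact and the charts are finite over bidiscs of $Y$. The first assertion follows by \cite[III.$\mathcal G$.2.15]{BH}. The components in question are closed, connected, and locally the fixed set of a rotation. They are therefore locally convex, hence convex.
\end{prv}

\subsection{A non compact family of orbicurves}\label{family}

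Forgetting the fifth point gives a fibration $p:Y\to\PP^1$. The divisor $\partial Y$ consists of four sections and of the fibres over $0,1,\infty$, each with two components and one node. There is an exact sequence
$$1\to F\to\pi_1(Y^\circ)\to\Lambda\to1,\qquad F=\langle x_1,x_2,x_3,x_4\mid x_1x_2x_3x_4\rangle,$$
where $\Lambda=\pi_1(\PP^1\setminus\{0,1,\infty\})$ and the $x_i$ are standard positive loops around the four punctures of a fibre.

I will use the following facts about a word hyperbolic, virtually compact special group.
\begin{itemize}
\item[(W1)] Its quasiconvex subgroups are separable \cite{HW}.
\item[(W2)] Given elements $w_1,\dots,w_r$, its quotient by $\nc{w_1^n,\dots,w_r^n}$ is hyperbolic and virtually compact special for all sufficiently divisible $n$.
\end{itemize}
The second fact is the malnormal special quotient theorem \cite{Wise,AGM}. It is applied to the almost malnormal family of maximal virtually cyclic subgroups containing the $w_i$ of infinite order, one for each conjugacy class.

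Fix a positive multiple $N$ of $5$ and an integer $e\ge1$. The real line cuts $\PP^1$ into two triangles with vertices $0,1,\infty$. We construct triangulated closed discs $B_0\subset B_1\subset\cdots$ mapping to $\PP^1$. The disc $B_0$ is one triangle. Given $B_k$, choose a large multiple $n_k$ of $2eN$. Add a ring of triangles so that each boundary vertex of $B_k$ becomes an interior vertex lying on $2n_k$ triangles, all new vertices being on the boundary. This is $B_{k+1}$. The union $B$ is a simply connected Riemann surface, a covering of $\PP^1$ branched at the vertices.

Pull back $p$ to $B$. Over a vertex of ramification index $n$ the node becomes the singularity $xy=s^n$. Give it the orbifold chart $x=u^n$, $y=v^n$, $s=uv$, on which $\mu_n$ acts by $(\zeta,\zeta^{-1})$. Put weight $N$ on the four sections. The result is an admissible orbifold $\E$, proper over $B$.

Let $\E_k$ be the part of $\E$ over the interior of $B_k$ and $\Gamma_k=\pi_1(\E_k)$. The group $\Gamma_0=F/\nc{x_i^N}$ is cocompact Fuchsian. By van Kampen, $\Gamma_{k+1}$ is the quotient of $\Gamma_k$ by the $n_k$-th powers of finitely many vanishing cycles, one for each boundary vertex of $B_k$. By (W2), \emph{we may and do choose the $n_k$ so that every $\Gamma_k$ is hyperbolic and virtually compact special.}

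Put $\Gamma=\pi_1(\E)=\varinjlim\Gamma_k$ and let $\U$ be the universal covering of $\E$. The group $\Gamma$ acts properly on $\U$.

\subsection{Compactification}

Call a subgroup $H\subset\Gamma$ \emph{quasiconvex} if its orbits in $\U$ are quasiconvex. Equivalently, $H$ is finitely generated and its orbit maps are quasi-isometric embeddings. A \emph{core} for $H$ is a closed, path connected, $H$-invariant set $Z\subset\U$ with $Z/H$ compact. It is $\lambda$-quasiconvex for some $\lambda$. Write $Z_r$ for its open $r$-neighbourhood. By convexity of the metric, a geodesic with ends in $Z_r$ lies in $Z_{r+\lambda}$. In particular, loops in $Z_r$ are null-homotopic in $Z_{r+\lambda}$.

\begin{prop}\label{compact}
Let $H$ be quasiconvex with core $Z$. For every $R>0$ there is a compact admissible orbifold $\cS$, with projective moduli space, which contains $[Z_R/H]$ as an open suborbifold over $Y$.
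\end{prop}

\begin{prv}
We first embed $[Z_R/H]$ in a finite covering of some $\E_k$. Choose $k$ such that $Z_{R+1+\lambda}$ lies in the preimage $\U_k\subset\U$ of $\E_k$. The universal covering of $\E_k$ is a Galois covering of $\U_k$, and $Z_{R+1}$ lifts homeomorphically to it. Fix a lift. The elements of $\Gamma_k$ which lie over $H$ and preserve this lift form a subgroup mapping isomorphically onto $H$. We identify it with $H$.

The orbit map $\Gamma_k\to\U$ is Lipschitz and restricts to a quasi-isometric embedding of $H$. Thus $H$ is quasiconvex in $\Gamma_k$, and separable by (W1). By cocompactness, the elements of $\Gamma_k$ which do not move the lift of $Z_R$ off itself form finitely many double cosets of $H$. Choose a finite index subgroup containing $H$ and missing the other double cosets. In the corresponding finite covering $\E'\to\E_k$, the orbifold $[Z_R/H]$ is embedded.

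It remains to embed $\E'$ in a compact admissible orbifold. Let $B_k^\circ$ be the interior of $B_k$ with the vertices removed. Its dual graph immerses in that of $\PP^1\setminus\{0,1,\infty\}$, so $\Lambda_k=\pi_1(B_k^\circ)$ is a finitely generated subgroup of $\Lambda$. The part of $\E'$ over $Y^\circ$ has fundamental group $P_k\subset\pi_1(Y^\circ)$. Since $F\to\Gamma_k$ is onto, $P_k$ is an extension of $\Lambda_k$ by a finite index subgroup $F'\subset F$.

The normalizer $\mathcal N$ of $F'$ has finite index in $\pi_1(Y^\circ)$. The group $\mathcal N/F'$ is finite-by-free, hence virtually free, so its finitely generated subgroups are separable. There is therefore a finite index subgroup $P'\subset\mathcal N$ with $P_k\subset P'$ and $P'\cap F=F'$. By Hall's theorem in the form of \cite{Sta}, $B_k^\circ$ embeds in the covering defined by a finite index subgroup $\Lambda'\supset\Lambda_k$ of $\Lambda$. This remains true after intersecting $\Lambda'$ with $p_*P'$, so assume $\Lambda'\subset p_*P'$.

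Let $S\to Y$ be the normal projective surface, finite over $Y$, defined by $P'\cap p_*^{-1}(\Lambda')$. Since $P'\cap p_*^{-1}(\Lambda_k)=P_k$, the part of $S$ over the interior of $B_k$ is the moduli space of $\E'$. Give an exponent to each component of the preimage of $\partial Y$ in $S$. A component meeting $\E'$ keeps the exponent it has there, which is $N$ or the index of the vertex below it. Any other component gets five times its ramification index. Near a crossing, $S$ is defined by a lattice $\mathcal L\subset\Z^2$ containing $a\Z\times b\Z$, where $a,b$ are the exponents. We take $A=\mathcal L/(a\Z\times b\Z)$, and similarly at the other points. This defines $\cS$.
\end{prv}

\subsection{Killing the isotropy groups}

Let $H$ be quasiconvex and assume:
\begin{equation}\label{isol}
\text{every nontrivial element of $H$ has at most one fixed point in $\U$.}
\end{equation}
Let $K\lhd H$ be generated by the elements of finite order, and let $Z$ be a core containing their fixed points. The normal surface $Z_1/H$ has finitely many quotient singularities. Let $O$ be its minimal resolution. The unramified covering $Z_1/K\to Z_1/H$ defines a homomorphism $\pi_1(O)\to H/K$.

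\begin{lem}\label{displ}
For every $c$ there is an $r$ such that $d(x,hx)>c$ for all $h\in H\setminus\{1\}$ and all $x\in\U\setminus Z_r$.
\end{lem}

\begin{prv}
Otherwise there are $h_j\ne1$ and $x_j$ with $d(x_j,h_jx_j)\le c$ and $d(x_j,Z)\to\infty$. After conjugating, nearest points $z_j\in Z$ to $x_j$ stay in a compact set. Projection to a quasiconvex set is coarsely Lipschitz, so $d(z_j,h_jz_j)$ is bounded. Along a subsequence $h_j=h$ is constant and $x_j$ tends to a boundary point $\xi\notin\partial Z$ fixed by $h$. If $h$ has infinite order, it is loxodromic with both fixed points in $\partial Z$. If it has finite order, it fixes a point of $\U$ and the ray from this point to $\xi$. Both cases are impossible.
\end{prv}

\begin{prop}\label{filling}
There are a compact orbifold surface $\X$ with projective moduli space, containing $O$ as an open subset, and an injection $H/K\hookrightarrow\pi_1(\X)$ compatible with the homomorphisms from $\pi_1(O)$.
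\end{prop}

The proof uses rotating families. Let a group act isometrically on a $\delta$-hyperbolic geodesic space. Let $\mathcal C$ be an invariant set of points at mutual distance $\ge200\delta$, and $(K_c)_{c\in\mathcal C}$ an equivariant family of subgroups with $K_c$ fixing $c$. The family is \emph{very rotating} if, whenever $g\in K_c\setminus\{1\}$, $d(x,c),d(y,c)\in[20\delta,40\delta]$ and $d(gx,y)\le15\delta$, every geodesic from $x$ to $y$ contains $c$. In this case each element of the group generated by the $K_c$ is loxodromic or lies in some $K_c$ \cite[Theorem 5.3]{DGO}.

\medskip
\begin{prv}
Take $\cS$ from Proposition \ref{compact}, with $R$ to be chosen. Let $\U'$ be its universal covering and $\Pi=\pi_1(\cS)$. The map $Z_{R-\lambda}\to\cS$ is trivial on fundamental groups, so it lifts to a local isometry into $\U'$, equivariant for a homomorphism $H\to\Pi$. Local geodesics in $\U'$ are geodesics, so the lift is an isometric embedding on $Z_{R'}$, where $R'=R-2\lambda$.

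Being an injective morphism of coverings, the lift identifies $Z_{R'}$ with a component of the preimage of $[Z_{R'}/H]$, and $H$ with its stabilizer. This component is open and the closures of the smaller neighbourhoods of $Z$ in it are complete. It is therefore the whole $R'$-neighbourhood of $Z$ in $\U'$. So the translates $gZ$, $g\in\Pi/H$, are at mutual distance $\ge2R'$.

Let $\lambda<r<R'-1$. By thinness of quadrilaterals, $\overline{Z_r}$ is quasiconvex with a universal constant. Collapse each of its translates to a point, called an apex, and give the quotient $\mathbb X$ its length metric. It is geodesic, because the translates are locally finite and $H$ is cocompact on $\overline{Z_r}$. Coning off uniformly quasiconvex sets preserves hyperbolicity with uniform constants \cite[Proposition 2.6]{KR}. Hence $\mathbb X$ is $\delta$-hyperbolic for a \emph{universal} $\delta\ge1$.

Now choose $r$ by Lemma \ref{displ} with $c=95\delta$, and then $R$ such that $R'>r+200\delta$. The apices are $200\delta$-separated. Attach $gKg^{-1}$ to the apex of $g\overline{Z_r}$. By the choice of $r$:
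\begin{itemize}
\item[($*$)] if $g\in K_c\setminus\{1\}$ and $0<d(x,c)\le40\delta$, every path of length $\le95\delta$ from $x$ to $gx$ passes through $c$.
\end{itemize}
Indeed such a path meets no other apex, so it is a path in $\U'$ if it misses $c$. In the situation of the very rotating condition, $[x,y]$ has length $\le80\delta$, while $[y,gx]$ has length $\le15\delta$ and misses $c$. So $[x,y]$ contains $c$, and the family is very rotating.

Let $h\ne1$ lie in $H$ and in the normal closure $\nc K$ of $K$ in $\Pi$. It fixes the apex $c_0$ of $\overline{Z_r}$, hence lies in some $K_c$. If $c\ne c_0$, take $x\in[c,c_0]$ at distance $30\delta$ from $c$. Thinness of bigons gives $d(x,hx)\le10\delta$, contradicting ($*$). Thus $H\cap\nc K=K$.

Define $\X$ by replacing $[Z_1/H]\subset\cS$ with $O$. The exceptional set over a quotient singularity is a tree of rational curves, so van Kampen gives $\pi_1(\X)=\Pi/\nc K$.
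\end{prv}

\subsection{From orbifolds to surfaces}

The next lemma is a variant of a known argument, see \cite{KV}, \cite{OA2} and \cite{HuWu}.

\begin{lem}\label{surface}
Let $C'$ be a projective curve, possibly disconnected, with at most nodes, and let $C'\to O$ be holomorphic. There are a smooth projective surface $X\supset C'$ and a map $X\to\X$ which extends the given one and induces an isomorphism of fundamental groups.
\end{lem}

\begin{prv}
Consider the orbifold $\PP\big((T_\X\oplus\mathcal O)^{\oplus3}\big)\times\PP^3$. Its moduli space $M$ is projective, since a power of the tautological bundle descends to a relatively ample bundle. A nontrivial isotropy element has at least two eigenvalues on $T_\X\oplus\mathcal O$. So the locus $M^\circ$ of trivial isotropy has a complement of codimension $\ge3$, and $\pi_1(M^\circ)=\pi_1(\X)$.

Embed $C'$ in $M^\circ$ by means of a trivial summand and of an embedding in $\PP^3$. Since $C'$ has only nodes, a general complete intersection surface $X$ of high multidegree containing $C'$ is smooth and lies in $M^\circ$ \cite{KA}. The smooth complete intersections of this multidegree contained in $M^\circ$ form a connected family. For its general member, hence for all members, the inclusion in $M^\circ$ is an isomorphism on $\pi_1$ by the Lefschetz theorem for quasi-projective manifolds \cite[II.5.1]{GM}.
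\end{prv}

\section{Quasiconvex subgroups with a prescribed quotient}

We look for a subgroup $H$ with $H/K=G$. It will be a free group amalgamated with subgroups of triangle groups. I begin with the combinatorics, which does not depend on $\E$.

\subsection{Frames and ribbons}

Let $\Psi=\langle y_1,y_2,y_3\mid y_1^7,y_2^7,y_3^7\rangle$ and $\Psi_{ij}=\langle y_i,y_j\rangle$.

\begin{defi}
A \emph{frame} is a finite connected bipartite graph $\T$ whose vertices are \emph{joints} and \emph{pins}. Each pin has a colour $1$, $2$ or $3$. Each joint has three edges, leading to pins of the three colours. The edges at each pin carry distinct \emph{positions} in $\Z/7$.
\end{defi}

A path which passes through a pin of colour $i$ from position $s$ to position $s'$ reads $y_i^{s'-s}$. Reduced paths read reduced words. So, once a base joint is chosen, $\pi_1(\T)$ is a free subgroup $\Phi\subset\Psi$. The universal covering of $\T$ is a subtree of the Bass--Serre tree of $\Psi$, whose joints are the elements $\psi$ and whose pins are the cosets $\psi\langle y_i\rangle$.

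A \emph{ribbon} of type $ij$ is a finite connected bipartite graph $\Theta$ with pins of colours $i$ and $j$, the edges at each pin carrying distinct positions. The ribbons of a frame are the components obtained by deleting the pins of one colour, the joints becoming midpoints of edges. The positions order the edges at each pin cyclically. Hence $\Theta$ lies in a closed oriented surface $C_\Theta$, which it cuts into discs, its faces.

Let $\Theta_0$ be the ribbon with two pins and seven edges, the edge $s$ having positions $s$ and $-s$. It consists of seven meridians of a sphere. Call $\Theta$ \emph{balanced} if it has a map to $\Theta_0$ preserving colours and differences of positions. This means that $y_i$ and $y_j$ have the same exponent sum modulo $7$ along every loop. Call $\Theta$ \emph{full} if each pin has seven edges. The full balanced ribbons are the finite connected coverings of $\Theta_0$.

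\begin{lem}\label{complete}
A balanced ribbon $\Theta$ extends to a full balanced ribbon with the same surface $C_\Theta$.
\end{lem}

\begin{prv}
Divide the equator of $C_{\Theta_0}$ into seven arcs, each crossed by one meridian. Both hemispheres become heptagons. For each pin of $\Theta$ take a copy of the corresponding hemisphere, and glue these copies along the sides given by the edges of $\Theta$. We obtain $C_\Theta$ with some discs removed. Each boundary circle maps to a closed edge path in the equator.

If this path backtracks, the two sides involved belong to opposite hemispheres and we glue them together. This shortens the path and keeps its winding number. If it does not backtrack, its winding number is nonzero and we glue a copy of the opposite hemisphere along one side. This lowers the absolute value of the winding number by one. After finitely many steps every hole is filled by a disc. The dual graph of the resulting tiling is the required ribbon.
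\end{prv}

\subsection{A frame attached to $\rho$}

Let $C,G,\rho$ be as in Theorem \ref{main}. By Belyi's theorem \cite{Bel} there is a map $\beta:C\to\PP^1$ branched only over $0,1,\infty$.

\begin{prop}\label{frame}
There are a frame $\T$, a set $\mathcal R$ of full balanced ribbons of $\T$ and a member $\Theta_C\in\mathcal R$ with the following properties.
\begin{enumerate}[(a)]
\item The space $\T\cup\bigcup_{\Theta\in\mathcal R}C_\Theta$ has fundamental group $G$.
\item $\Theta_C=\beta^{-1}(\Theta_1)$ for a full balanced ribbon $\Theta_1\subset\PP^1=C_{\Theta_1}$ having $0,1,\infty$ in distinct faces. Thus $C_{\Theta_C}=C$ as oriented surfaces, and its inclusion in the space of (a) induces $\rho$.
\item For the other $\Theta\in\mathcal R$ the surface $C_\Theta$ is a sphere.
\item There is a subframe $\T'$ with $\pi_1(\T')\to G$ onto, each joint of which lies on a ribbon of type $12$ in $\mathcal R\setminus\{\Theta_C\}$.
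\end{enumerate}
\end{prop}

\begin{prv}
\emph{Step 1: frames from complexes.} Let $L$ be a finite connected complex obtained by gluing triangles along edges, with connected vertex links. Suppose its vertices are coloured so that each triangle has the three colours. Suppose also that they carry labels in $\Z/7$ such that the triangles containing any given edge have distinct labels at the opposite vertex.

The dual graph of $L$ is then a frame. The joints are the triangles. The pins are the edges, with the colour they miss. The positions are the labels of the opposite vertices. This frame is a deformation retract of $L$ minus its vertices, and its ribbons are the vertex links. They are balanced: passing through a pin of colour $i$ changes only the vertex of colour $i$, and the exponent of $y_i$ is the change of its label, so all exponent sums vanish along a loop.

\emph{Step 2: the polyhedron.} Let $\theta\subset\PP^1$ be a theta graph with $0,1,\infty$ in its three faces. Divide each of its three arcs into three edges and colour the vertices alternately $1$ and $2$. Give the label $0$ to the two trivalent vertices, and the labels $1,2,3$ to the neighbours of each of them, in counterclockwise order. The graph $\theta_C=\beta^{-1}(\theta)$ inherits colours and labels. It is connected and cuts $C$ into discs.

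Add handles inside one of these discs to get a surface $\Sigma\supset\theta_C$ with a surjection $\pi_1(\Sigma)\to G$ which agrees with $\rho$ on $\pi_1(\theta_C)$. The kernel is normally generated by finitely many loops. Put them in general position with respect to one another and to $\theta_C$. Adding null-homotopic loops, we may assume that together with $\theta_C$ they cut $\Sigma$ into discs.

Let $L'$ be obtained from $\Sigma$ by attaching a disc along each loop, and $\theta_C\times[0,1]$ along $\theta_C\times\{0\}$. Then $\pi_1(L')=G$. Let $L$ be the union of $L'$ and of the cone over $\theta_C\times\{1\}$. Triangulate the cone in the obvious way, and give its apex $v_0$ the colour $3$ and the label $0$. The link of $v_0$ is $\theta_C$, with the cyclic orders coming from $C$.

The link of any other point of $L$ is homeomorphic to a circle, to a theta graph or to the complete graph $K_4$. The third case occurs at finitely many points, namely the crossings and the trivalent vertices in $\Sigma$. The second case occurs along arcs, the \emph{triple lines}, which join these points to one another or to $v_0$. Three \emph{wings} of $L$ meet along each triple line.

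\emph{Step 3: making the links spherical.} For each $K_4$ link choose an embedding in an oriented sphere. Together with the labels in the cone, this prescribes a cyclic order of the three wings at each end of each triple line. Subdivide each triple line, outside the cone, into at least two edges. Choose the parity of their number so that the edges of the line can be given alternating cyclic orders, with the prescribed ones at the ends. A theta graph with opposite cyclic orders at its two vertices lies in a sphere. So, with these orders, all links other than that of $v_0$ will be spherical.

Colour the vertices introduced so far so that adjacent ones have different colours. The $2$-cells of $L'$ are now properly coloured polygons, and such a polygon has a properly coloured triangulation. Indeed, if it uses two colours only, cone it off with the third one. Otherwise three consecutive vertices have distinct colours; cut off the triangle they span and proceed by induction. Give the label $0$ to the vertices which have no label yet.

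Finally replace each triangle of $L'$ by the seven other faces of an octahedron of which it is a face, antipodal vertices having the same colour. Each new vertex is opposite to exactly one old edge. We can thus label the new vertices by $4,5,6$ so that the labels around each old edge are distinct and, on the triple lines, come in the chosen cyclic order. A new edge lies in two triangles, whose opposite vertices are an old one and a new one. All old labels lie in $\{0,1,2,3\}$, so Step 1 applies.

Let $\T$ be the dual graph of $L$, $\T'$ that of $L'$, and $\mathcal R$ the set of all vertex links. Attaching a sphere along a link has the same effect on $\pi_1$ as restoring the vertex. Doing so at all vertices but $v_0$ gives $\pi_1(L\setminus\{v_0\})=G$. Attaching $C$ along $\theta_C$ adds no relation. Thus (a), (c) and (d) hold, but the ribbons are not yet full.

\emph{Step 4: completion.} At each vacant position of each pin, attach a new joint with two new pins. This adds pendant edges to the ribbons of $\mathcal R$. The only pins with vacant positions are now the new ones, and each of them lies on just one ribbon of $\mathcal R$. So we can complete these ribbons independently of one another by Lemma \ref{complete}, giving each added joint a new pin of the missing colour. For the link of $v_0$, complete instead $\theta$ with its pendant edges to a ribbon $\Theta_1$ avoiding $0,1,\infty$, and take its preimage under $\beta$. These operations change neither the surfaces $C_\Theta$ nor the homotopy type of the space in (a).
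\end{prv}

From now on $e$ is an integer such that each face of each $\Theta\in\mathcal R$ has $2d$ sides for some $d$ dividing $e$.

\subsection{The free product and the components of the singular fibres}

Let $N=7a$ with $5\mid a$, and let $\Delta=\langle t_1,t_2,t_3\mid t_i^N,\ t_1t_2t_3\rangle$. The $t_i^a$ are rotations of order $7$ about the vertices of an equilateral hyperbolic triangle whose sides tend to infinity with $a$. By ping-pong they generate a free product for large $a$. Fix such an $a$, and construct $\E$, $\Gamma$, $\U$ as in \ref{family} with these values of $N$ and $e$.

For $ij\in\{12,23,13,34\}$, the element $x_ix_j$ is represented by a simple closed curve which bounds a pair of pants with group $\langle x_i,x_j\rangle$. The curves for $12$ and $34$ coincide. Each of these three curves can be pinched along a path in $\PP^1\setminus\{0,1,\infty\}$, and this path lifts to a path in $B$ ending at a vertex. The pair of pants then becomes a component of a singular fibre of $\E$, an orbifold $\PP^1(N,N,n)$ with $2eN\mid n$.

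Call \emph{vertical disc} a component of the preimage in $\U$ of a component of a singular fibre. Vertical discs are convex by Lemma \ref{cat}, hence simply connected, and their stabilizers act cocompactly. We have obtained four vertical discs $V_{ij}$, lying over distinct lines of $Y$, with $V_{12}\cap V_{34}\neq\emptyset$. The stabilizer of $V_{ij}$ is $\Delta_{ij}=\langle x_i,x_j\rangle\subset\Gamma$, acting as a triangle group $(N,N,n)$ with standard generators.

\begin{lem}\label{psi}
The assignment $y_i\mapsto x_i^a$ embeds $\Psi$ in $\Gamma$ as a quasiconvex subgroup. One has $\Psi\cap\Delta_{ij}=\Psi_{ij}$ for $ij\in\{12,23,13\}$, and $\Psi\cap\Delta_{34}=\langle y_3\rangle$.
\end{lem}

\begin{prv}
Forgetting the fourth point gives a second fibration $Y\to\PP^1$. All exponents of $\E$ along $\partial Y$ are multiples of $N$, so this defines a map $\E\to\PP^1(N,N,N)$. The induced homomorphism $f:\Gamma\to\Delta$ sends $x_1,x_2,x_3,x_4$ to $t_1,t_2,t_3,1$. Hence $\Psi$ embeds, and $f$ is injective on it.

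The same fibration is a smooth map from the compact orbifold of weight $5$ to $\PP^1(5,5,5)$, so it is Lipschitz. It therefore lifts to an $f$-equivariant Lipschitz map from $\U$ to the universal covering of $\PP^1(N,N,N)$, with the length metric pulled back from $\PP^1(5,5,5)$. The group $\Delta$ acts properly and cocompactly on the latter space, and finitely generated subgroups of $\Delta$ are undistorted. So $\Psi$ is quasiconvex.

Let $\{i,j,k\}=\{1,2,3\}$. When the $k$-th puncture is filled in, every vanishing cycle becomes a loop around a puncture. Hence there is a homomorphism $f':\Gamma\to\Delta$ sending $x_i,x_j,x_k$ to $t_i,t_j,1$. It agrees with $f$ on $\Delta_{ij}$ and maps $\Psi$ to $f(\Psi_{ij})$. This gives $\Psi\cap\Delta_{ij}=\Psi_{ij}$. Finally $f(\Delta_{34})$ is finite, and $\langle y_3\rangle$ is a maximal finite subgroup of $\Psi$.
\end{prv}

Call an element of $\Gamma$ \emph{nodal} if it is nontrivial and fixes a point of $\U$ lying over a node. It acts there as $(\zeta,\zeta^{-1})$. Its fixed set being convex, it has no other fixed point.

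The next lemma realizes the surfaces $C_\Theta$ as quotients of vertical discs. It uses reflection groups in the manner of \cite{Sco}.

\begin{lem}\label{caps}
Let $\Theta\in\mathcal R$ have type $ij$. Choose a base edge, so that $\pi_1(\Theta)\subset\Psi_{ij}\subset\Delta_{ij}$. Given a finite subset of $\Delta_{ij}\setminus\pi_1(\Theta)$, there is a finite index subgroup $H_\Theta\subset\Delta_{ij}$ which avoids it, contains $\pi_1(\Theta)$, and has the following properties.
\begin{enumerate}[(i)]
\item Its nontrivial torsion elements are nodal.
\item $V_{ij}/H_\Theta$ is the oriented surface $C_\Theta$, compatibly with the maps from $\pi_1(\Theta)$.
\item If $\Theta=\Theta_C$, this identification is isotopic to a biholomorphism with $C$.
\end{enumerate}
Similarly, any finite subset of $\Delta_{34}\setminus\{1\}$ is avoided by a finite index subgroup satisfying (i) whose quotient curve is rational.
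\end{lem}

\begin{prv}
In this proof $V=V_{ij}$ carries its Poincar\'e metric. Let $W$ be the kernel of $\Delta_{ij}\to\Z/N$, $x_i\mapsto1$, $x_j\mapsto-1$. Then $[V/W]$ is a sphere with $N$ cone points of order $n$ on the equator, all lying over the node. So every subgroup of $W$ satisfies (i). The preimage of the equator cuts $V$ into regular $N$-gons with angles $\pi/n$. Let $T$ be the tile centred at the fixed point of $x_i$. The group $W$ is the orientation preserving subgroup of the reflection group of $T$.

The subgroup $\Xi=W\cap\Psi_{ij}$ is the fundamental group of $\Theta_0$, drawn on this sphere as seven equally spaced meridians. These meridians cross every $a$-th side of $T$. Thus $\Xi$ consists of the even words in the reflections $r_1,\dots,r_7$ in these sides. The sides are pairwise non adjacent and $T$ has acute angles, so they lie on seven disjoint geodesics. These geodesics bound a convex region $\Omega\supset T$.

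Put $T_0=T$ and let $T_{k+1}$ be the union of the tiles meeting $T_k$. By induction, $T_k$ is a convex polygon and each vertex on its boundary lies in at most two of its tiles. So $\Omega_k=\Omega\cap T_k$ is a compact convex polygon with angles $\pi/n$ or $2\pi/n$. As $n$ is even, it is the fundamental domain of a reflection group. Let $W_k\subset W$ be the orientation preserving subgroup. It has finite index and contains $\Xi$. The sets $\langle r_1,\dots,r_7\rangle\,\Omega_k$ exhaust $V$, and an element of $W_k\setminus\Xi$ moves the centre of $T$ out of the $k$-th one. So a given element of $\Delta_{ij}\setminus\Xi$ lies in only finitely many $W_k$.

The orbifold $[V/W_k]$ is the double of $\Omega_k$. It is a sphere containing $\Theta_0$. Each face of $\Theta_0$ contains a corner of $\Omega_k$, that is, a cone point of order $n$ or $n/2$. Choose one in each face. The covering $\Theta\to\Theta_0$ extends to a covering $C_\Theta\to V/W_k$ branched only over the chosen points. Its ramification indices divide $e$, hence $n/2$. It is therefore an orbifold covering, defined by a finite index subgroup $H_\Theta\subset W_k$ with $H_\Theta\cap\Xi=\pi_1(\Theta)$. For large $k$ this subgroup avoids the given finite set, and (ii) holds.

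For $\Theta_C$, take the covering to be $\beta$ followed by $\PP^1=C_{\Theta_1}\to V/W_k$, where $0,1,\infty$ map to chosen points. The complex structure pulled back to $\PP^1$ is isotopic to the standard one relative to $\{0,1,\infty\}$, since a sphere with three marked points has trivial Teichm\"uller space. The isotopy lifts to $C$, which proves (iii).

For $\Delta_{34}$, use the doubles of the polygons $T_k$ themselves.
\end{prv}

\subsection{A combination lemma}

The following is a version of Gitik's combination theorem \cite{Git}.

\begin{lem}\label{comb}
Let $\Phi\subset\Gamma$ be quasiconvex. Let $V_1,\dots,V_s$ be vertical discs in distinct $\Phi$-orbits, with stabilizers $\Delta_l$, and put $\Phi_l=\Phi\cap\Delta_l$. There are finite sets $S_l\subset\Delta_l\setminus\Phi_l$ with the following property. If $H_l\subset\Delta_l$ are finite index subgroups containing $\Phi_l$ and avoiding $S_l$, then $\Phi$ and the $H_l$ generate a quasiconvex subgroup, which is the amalgam of $\Phi$ with the $H_l$ along the $\Phi_l$.
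\end{lem}

\begin{prv}
Fix $o\in\U$. Below, ``bounded'' means bounded independently of the $H_l$. Since $\Gamma$ acts properly, if two subgroups act cocompactly on two closed sets, their intersection acts cocompactly on the intersection of the closed $r$-neighbourhoods. This has two consequences.

First, the nearest point projection of one translate of a $V_l$ to a different translate of a $V_{l'}$ has bounded diameter. Indeed the two stabilizers have finite intersection, for otherwise the axis of a loxodromic element would lie in both discs. So the projection is bounded for each pair. The bound is universal for distant pairs, and by local finiteness the other pairs fall into finitely many orbits.

Second, the projection of $\Phi o$ to $V_l$ lies at bounded distance from $\Phi_l o$. Indeed the geodesic from $o$ to $x\in\Phi o$ passes near the projection of $x$, which is therefore near both $V_l$ and the quasiconvex set $\Phi o$.

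Let $S_l$ consist of the $h\in\Delta_l\setminus\Phi_l$ with $d(o,ho)\le\ell$, where $\ell$ is large. Let $h$ be an element of the abstract amalgam which is not in $\Phi$. The geodesic from $\Phi$ to $h\Phi$ in its Bass--Serre tree gives a sequence
$$O_0,\ W_1,\ O_1,\ \dots,\ W_k,\ O_k\qquad(k\ge1).$$
Here the $O_j$ are translates of $\Phi o$, with $o\in O_0$ and $ho\in O_k$, and $W_j$ is a translate of some $V_l$ passing at bounded distance from $O_{j-1}$ and from $O_j$. The hypotheses on the $V_l$ and $\Phi_l$ imply $W_j\ne W_{j+1}$.

Let $[q_j,p_{j+1}]$ be a shortest segment from $W_j$ to $W_{j+1}$. Let $p_1$ be the projection of $o$ to $W_1$ and $q_k$ that of $ho$ to $W_k$. By the first fact, $p_j$ and $q_j$ are at bounded distance from the projections of $O_{j-1}$ and $O_j$ to $W_j$. The set $H_l\setminus\Phi_l$ is a union of double cosets of $\Phi_l$, so the second fact gives $d(p_j,q_j)\ge\ell-O(1)$.

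Consider the broken geodesic $o,p_1,q_1,\dots,p_k,q_k,ho$. By the first fact, each portion $p_j,q_j,p_{j+1},q_{j+1}$ is geodesic up to a bounded additive error. So are the portions $o,p_1,q_1$ and $p_k,q_k,ho$. Consecutive portions overlap along a length $\ell-O(1)$. For large $\ell$, the local-to-global principle shows that the whole path is a quasigeodesic with uniform constants. In particular $ho\ne o$, so the amalgam embeds. The path stays within a distance independent of $h$ from the orbit of $o$, because $\Phi o$ is quasiconvex and $H_l$ is cocompact on $V_l$. Hence this orbit is quasiconvex.
\end{prv}

\subsection{Proof of Theorem \ref{main}}

Let $\Phi=\pi_1(\T)\subset\Psi$, with $\T$ as in Proposition \ref{frame}. It is finitely generated in the virtually free group $\Psi$, hence quasiconvex in $\Gamma$ by Lemma \ref{psi}. Consider the following vertical discs, where $\psi\in\Psi$ denotes a joint of the universal covering of $\T$.
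\begin{itemize}
\item For each $\Theta\in\mathcal R$, of type $ij$, the disc $\psi V_{ij}$, with $\psi$ over an edge of $\Theta$.
\item For each pin of colour $3$ of $\T'$, the disc $\psi V_{34}$, with $\psi$ over an adjacent joint.
\end{itemize}
By Lemma \ref{psi}, two joints give the same disc $\psi V_{ij}$ exactly when they lie in the same coset of $\Psi_{ij}$, and the same disc $\psi V_{34}$ exactly when they share their pin of colour $3$. So the listed discs lie in distinct $\Phi$-orbits. Their stabilizers in $\Phi$ are $\psi\pi_1(\Theta)\psi^{-1}$ in the first case and trivial in the second.

Apply Lemma \ref{comb} to the conjugates $H_l$ of subgroups given by Lemma \ref{caps}. We get a quasiconvex amalgam $H\subset\Gamma$. Since $\Phi$ is free, each torsion element of $H$ is conjugate into some $H_l$. So it is trivial or nodal, and \eqref{isol} holds.

The quotient of $H_l$ by the subgroup generated by its torsion is $\pi_1(V_l/H_l)$. This is $\pi_1(C_\Theta)$ for a disc of the first kind and is trivial for a disc of the second kind. Consequently
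$$H/K=\pi_1\Big(\T\cup\bigcup_{\Theta\in\mathcal R}C_\Theta\Big)=G.$$

Choose a core $Z$ containing the listed discs, and hence all fixed points of nontrivial elements of $H$. The disc attached to $\Theta_C$ gives a holomorphic map $C\to Z_1/H$, which lifts to $O$ since $C$ is a smooth curve. By Proposition \ref{frame}(b) and Lemma \ref{caps}, it induces $\rho:\pi_1(C)\to H/K$.

Next take the union of the discs $\psi V_{12}$ and $\psi V_{34}$, where $\psi$ runs over the joints of a connected lift of $\T'$. This union is connected: the two discs of a joint meet, and two joints sharing a pin share one of their discs. It is invariant under $\pi_1(\T')$. By Proposition \ref{frame}(c),(d), its image in $Z_1/H$ is a connected union of rational curves whose fundamental group maps onto $G$. Its total transform in a suitable blow-up of $O$ is a connected simple normal crossing curve $D$ with the same two properties.

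Proposition \ref{filling} and Lemma \ref{surface}, applied to $C'=C\sqcup D$, now give the surface $X$. \hfill$\Box$

\section{Final remarks and open questions}

\subsection{The role of number fields}

Let us prove Theorem \ref{belyi}. The group of an induced covering is a finitely generated subgroup of a finitely presented group, so it is recursively presented. Conversely, a recursively presented quotient of $\pi_1(C)$ embeds in a finitely presented group by Higman's theorem \cite{Hig}. So (i) implies (ii) by Theorem \ref{main}. Clearly (ii) implies (iii).

Assume that $C$ cannot be defined over a number field. Choose a smooth projective family over a smooth connected $\bar\Q$-variety $S_0$ having $C$ as its fibre at a complex point lying over the generic point. The map from $S_0$ to the moduli space is not constant, and by Torelli's theorem neither is the period map. The monodromy on $H^1(C,\Z)$ is then infinite, since otherwise the period map would give nonconstant bounded holomorphic functions on a finite covering of $S_0$. So it contains an element $\phi$ of infinite order. Some member $\rho$ of a basis of $H^1(C,\Z)$ has an infinite orbit under $\phi$. It is a surjection $\pi_1(C)\to\Z$.

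Suppose that the corresponding covering is induced by $X\supset C$. Spread out the pair $(X,C)$ as a smooth family over a smooth connected $\bar\Q$-variety $S$ dominating $S_0$. By Ehresmann's theorem, the monodromy of $S$ preserves the kernel of $\pi_1(C)\to\pi_1(X)$, so it preserves $\rho$ up to sign. But the image of $\pi_1(S)$ in $\pi_1(S_0)$ has finite index, so this monodromy contains a nontrivial power of $\phi$. This contradiction shows that (iii) implies (i). \hfill$\Box$

\subsection{Group theoretical forms of the Shafarevich conjecture}

Question 3.5 of \cite{Eys}, which reformulates the problem of \cite{BK}, asks whether the fundamental group of a connected union of components with finite fundamental group image again has finite image. Property SSC of \cite[\S3.5]{Eys} asks that an infinite image be always detected by linear representations. The Shafarevich conjecture and SSC are already known to fail by \cite{OA1}. Theorem \ref{main} measures the extent of the failure.

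\begin{coro}
Every finitely presented group occurs as the image in Question 3.5 of \cite{Eys}. Every smooth projective curve $C$ over a number field lies on a smooth projective surface $X$ such that $\pi_1(C)$ injects in $\pi_1(X)$ and has finite image in every finite dimensional complex representation of $\pi_1(X)$.
\end{coro}

\begin{prv}
The first assertion is the statement about $D$. For the second one take $\rho=\mathrm{id}$. The covering of $X$ defined by all representations of a given rank is holomorphically convex \cite{EKPR}. A component of the preimage of $D$ in it is a connected union of compact curves, hence is compact. So $G$ has finite image in these representations.
\end{prv}

\subsection{Higher dimensional analogue of Theorem \ref{main}}

Let $Z$ be a projective manifold defined over a number field, with a homomorphism $\rho$ from $\pi_1(Z)$ to a finitely presented group $G$. Apply Theorem \ref{main} to a smooth complete intersection curve $C\subset Z$ defined over a number field, and glue $X$ to $Z$ along $C$. Since $\pi_1(C)\to\pi_1(Z)$ is onto, the resulting compact complex space has fundamental group $\pi_1(X)$, and $\pi_1(Z)$ maps to it by $\rho$. I do not know how to make this ambient space smooth.

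\begin{ques}
Is every Galois covering of $Z$ with recursively presented group induced by the universal covering of a projective manifold containing $Z$?
\end{ques}

The example of \cite{OA2} is an instance with $\dim Z=2$.

\end{document}
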